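\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sch}{\mathscr S}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\ind}{\mathbf 1}
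\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\av}{av}

\title{\bf\Large Hydrodynamics for the partial exclusion process\\ in an unbounded random environment:\\ a sharp criterion and fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Floreani, Redig and Sau proved a quenched hydrodynamic limit in path space for the partial exclusion process on $\Z^d$ with stationary, ergodic and bounded maximal occupancies. We show that, for occupancies which are only integrable, this limit holds if and only if the effective conductivity of the medium is finite. The conductances themselves need not be integrable. Under the same condition we identify the non-equilibrium density fluctuations in every dimension. The main tool is an ergodic theorem in harmonic coordinates. Our analysis of these coordinates also gives the quenched invariance principle, in every dimension, for ergodic conductances such that $\omega$ and $1/\omega$ are integrable.
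\end{abstract}

\section{Introduction}

For a symmetric exclusion process in a static random medium, duality expresses the mean density through one random walk among random conductances. One therefore expects a diffusive hydrodynamic limit whenever this walk homogenizes. The known theorems of this kind assume uniform ellipticity, moment bounds or independence. These hypotheses are sufficient, but they do not tell which media produce a heat equation.

We answer this question for the partial exclusion process in random environment of Floreani, Redig and Sau \cite{FRS}. We then refine the resulting law of large numbers to a central limit theorem out of equilibrium.

\subsection{Model}

An environment $\sigma=(\alpha,\omega)$ consists of maximal occupancies $\alpha_x\in\N=\{1,2,\dots\}$, $x\in\Z^d$, and of conductances $\omega_{xy}=\omega_{yx}\in(0,\infty)$ on the nearest-neighbor bonds $x\sim y$. Its law is $\cP$, with expectation $\EE$, and $\tau_x$ is the translation by $x$. For a function $f$ of the environment we write $f_x:=f\circ\tau_x$. We set $\omega^i:=\omega_{0,e_i}$, so that $\omega^i_x=\omega_{x,x+e_i}$. The following is assumed throughout.

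\begin{assumption}[Ergodicity and integrability]\label{ass}
The law $\cP$ is stationary and ergodic under translations, $m:=\EE[\alpha_0]<\infty$, and $\EE[1/\omega^i]<\infty$ for $i=1,\dots,d$.
\end{assumption}

The partial exclusion process $(\eta_t)_{t\ge0}$ has state space $\prod_x\{0,\dots,\alpha_x\}$ and generator
\begin{equation}\label{eq:L}
L\varphi(\eta)=\sum_{x}\sum_{y\sim x}\frac{\omega_{xy}}{\alpha_x\alpha_y}\,\eta(x)\big(\alpha_y-\eta(y)\big)\big(\varphi(\eta-\delta_x+\delta_y)-\varphi(\eta)\big).
\end{equation}
The process $\mathrm{SEP}(\alpha)$ of \cite{FRS} is the case
\begin{equation}\label{eq:FRS}
\omega_{xy}=\alpha_x\alpha_y .
\end{equation}
Then $\omega\ge1$, and the only integrability required by Assumption \ref{ass} is $m<\infty$. This is needed just to write down the limit found in \cite{FRS}. The case $\alpha\equiv1$ is the simple exclusion process with random conductances.

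A single particle performs the random walk $(X_t)_{t\ge0}$ with generator
\[
Au(x)=\frac1{\alpha_x}\sum_{y\sim x}\omega_{xy}\big(u(y)-u(x)\big).
\]
Since the rates are unbounded, we kill this walk if it explodes. Accordingly, $\eta_t$ is the minimal process given by the stirring construction of Appendix \ref{app:ladder}, in which no particle enters from infinity. Absence of explosion will be part of our conclusion.

\subsection{Quenched hydrodynamics and earlier work}

Theorem 2.2 of \cite{FRS} states that, under \eqref{eq:FRS} and for bounded $\alpha$, the empirical density converges in path space to the solution of a heat equation, for almost every environment. Its proof combines the mild solution method of Nagy \cite{Na} and Faggionato \cite{Fa07} with an invariance principle from arbitrary starting points. Two lines of work go beyond bounded environments.

The first uses homogenization of resolvents and the corrected empirical measure of \cite{JL,GJ}. The most general result is that of Faggionato \cite{Fa22}; see also \cite{Fa24}. It treats simple exclusion on point processes, allows long jumps and needs no condition on $1/\omega$. In these respects it is more general than ours. On $\Z^d$, however, it requires $\EE[\omega^i]<\infty$.

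The second, due to Chiarini, Floreani and Sau \cite{CFS}, derives hydrodynamics from a quenched invariance principle from the origin. It covers i.i.d.\ conductances without moment conditions, and ergodic conductances under moment conditions which include $\EE[\omega^i]<\infty$. I.i.d.\ occupancies with infinite mean lead to a different, subdiffusive regime \cite{CFRS}.

We prove three results.
\begin{enumerate}
\item[(i)] The hydrodynamic limit holds \emph{if and only if} the effective conductivity is finite (Theorem \ref{th:hdl}). This condition is strictly weaker than $\EE[\omega^i]<\infty$, and no mixing is assumed. The closest analytic result we know is the $\Gamma$-convergence of unbounded integral functionals on bounded domains by Duerinckx and Gloria \cite{DG}. There, Dirichlet data are handled by relaxing the data or by softening the medium near the boundary. We work in the whole space with the medium unchanged.

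\item[(ii)] Under the same condition, the non-equilibrium density fluctuations converge to a generalized Ornstein--Uhlenbeck process (Theorem \ref{th:clt}). For equilibrium fluctuations in random media see \cite{GJ,FSV}. Out of equilibrium, Jara and Landim \cite{JL} treated elliptic conductances in $d=1$. We know of no earlier result of this kind for $d\ge2$, even in the bounded setting of \cite{FRS}.

\item[(iii)] If $\EE[\omega^i]<\infty$, the walk satisfies the quenched invariance principle (Theorem \ref{th:qip}). Under first moments of $\omega$ and $1/\omega$, this was proved by Biskup \cite{Bi} for $d\le2$ and was expected in all dimensions; see \cite[Section 3.1]{An}. For $d\ge3$, the best result we know is that of Bella and Sch\"affner \cite{BS}, who improved on \cite{ADS}. It requires $\omega\in L^p$ and $1/\omega\in L^q$ with $1/p+1/q<2/(d-1)$. Moments of order less than one do not suffice \cite{BBT}.
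\end{enumerate}

Section \ref{sec:main} contains the results on the particle system and a plan of the proofs. Section \ref{sec:hom} deals with the random walk. The hydrodynamic limit is proved in Section \ref{sec:hdl} and the fluctuation theorem in Section \ref{sec:clt}. The construction of the process and some auxiliary proofs are in the appendices.

\section{Main results and strategy of the proof}\label{sec:main}

Let $\Sch=\Sch(\R^d)$ be the Schwartz space and $\Sch'$ its dual. For a function $G$ on $\R^d$ put $G_N(x):=G(x/N)$. The empirical density field is
\[
\sX^N_t(G):=\frac1{N^d}\sum_{x}G_N(x)\,\eta_{tN^2}(x),\qquad G\in\Sch .
\]
In a fixed environment, $\P_\nu$ and $\E_\nu$ refer to the process with initial law $\nu$, and $\E_\eta$ to the process started from $\eta$.

\begin{definition}[Consistent initial laws]
In a fixed environment, initial laws $(\nu_N)$ are consistent with a measurable profile $\bar\rho:\R^d\to[0,1]$ if $\sX^N_0(G)\to m\int G\bar\rho$ in $\nu_N$-probability for every $G\in\Sch$.
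\end{definition}

\begin{definition}[Effective conductivity]
A cocycle is a family $(\Psi(x))_{x\in\Z^d}$ of integrable functions of the environment such that $\Psi(x+y)=\Psi(x)+\Psi(y)\circ\tau_x$ a.s. A real cocycle has slope $\xi\in\R^d$ if $\EE[\Psi(x)]=\xi\cdot x$. The effective conductivity in direction $\xi$ is
\begin{equation}\label{eq:a}
\mathfrak a(\xi):=\inf\Big\{\sum_{i=1}^d\EE\big[\omega^i\,\Psi(e_i)^2\big]:\ \Psi\text{ is a cocycle of slope }\xi\Big\}\in[0,\infty].
\end{equation}
\end{definition}

Our condition is that the conductivity be finite:
\begin{equation}\label{FC}\tag{FC}
\mathfrak a(\xi)<\infty\quad\text{for all }\xi\in\R^d .
\end{equation}
In that case $\mathfrak a(\xi)=\xi\cdot a\xi$ for a symmetric positive-definite matrix $a$ (Lemma \ref{le:Phi}), and we set
\[
\varSigma:=\frac{2a}{m},\qquad \cA:=\tfrac12\nabla\cdot\varSigma\nabla,\qquad \cS_t:=e^{t\cA}.
\]
Thus $\rho_t:=\cS_t\bar\rho$ is the bounded solution of $\partial_t\rho=\frac12\nabla\cdot(\varSigma\nabla\rho)$ with $\rho_0=\bar\rho$.

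\begin{theorem}[Sharp criterion for the quenched hydrodynamic limit]\label{th:hdl}
Let $d\ge1$.
\begin{enumerate}
\item[(a)] Suppose that \eqref{FC} holds. Then, for $\cP$-a.e.\ environment, the walk does not explode and, for all $T>0$ and $G\in\Sch$,
\begin{equation}\label{eq:uniform}
\lim_{N\to\infty}\ \sup_{\eta}\ \E_\eta\Big[\sup_{t\le T}\big|\sX^N_t(G)-\sX^N_0(\cS_tG)\big|\Big]=0 .
\end{equation}
Moreover, for every $\bar\rho$ and all initial laws consistent with $\bar\rho$, the fields $\sX^N$ converge weakly in $D([0,T],\Sch')$ to $(m\rho_t(z)\dd z)_{t\le T}$.

\item[(b)] Suppose that \eqref{FC} fails. Then, for $\cP$-a.e.\ environment and all $t>0$, $M>0$, $G\in\Sch$,
\[
\lim_{N\to\infty}\ \sup\Big\{\E_\eta\big|\sX^N_t(G)\big|:\ \sum_x\eta(x)\le MN^d\Big\}=0 .
\]
In particular, the convergence in {\rm(a)} does not hold with any matrix $\varSigma$.
\end{enumerate}
\end{theorem}

The next proposition, proved in Appendix \ref{app:aux}, compares \eqref{FC} with moment conditions.

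\begin{proposition}[Examples]\label{pr:ex}
Condition \eqref{FC} holds in each of the following cases:
\begin{enumerate}
\item[(i)] $\EE[\omega^i]<\infty$ for all $i$;
\item[(ii)] $d=1$;
\item[(iii)] for some $M$, the cluster of the origin in the graph of bonds with $\omega_{xy}>M$ has square-integrable diameter. This includes every environment with finite range of dependence.
\end{enumerate}
For the model \eqref{eq:FRS}, in every dimension there are environments with $\EE[\omega^1]=\infty$ which satisfy \eqref{FC}. For $d\ge2$ there are environments with $\EE[\alpha_0^p]<\infty$ for all $p<2$ in which the walk does not explode and \eqref{FC} fails.
\end{proposition}

So the boundedness assumed in \cite{FRS} can be replaced by $\EE[\alpha_0^2]<\infty$, and for $d\ge2$ the exponent $2$ cannot be lowered.

We next consider the fluctuations around the quenched mean,
\[
\sY^N_t(G):=N^{d/2}\big(\sX^N_t(G)-\E_{\nu_N}[\sX^N_t(G)]\big).
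\]

\begin{theorem}[Quenched non-equilibrium fluctuations]\label{th:clt}
Let $d\ge1$ and assume \eqref{FC}. The following holds for $\cP$-a.e.\ environment. Let $(\nu_N)$ be consistent with $\bar\rho$. Suppose that, for some $C<\infty$, all $N$ and all finitely supported $u$,
\begin{equation}\label{eq:var0}
\mathrm{Var}_{\nu_N}\Big(\sum_xu(x)\eta(x)\Big)\le C\sum_x\alpha_xu(x)^2 .
\end{equation}
Suppose also that $\sY^N_0(G)$ converges in law to $\sY_0(G)$ for all $G\in\Sch$, where $\sY_0$ is a random element of $\Sch'$. Then the finite-dimensional distributions of $\sY^N$ converge to those of
\[
\sY_t(G)=\sY_0(\cS_tG)+\sZ_t(G),
\]
where $\sZ$ is a centered Gaussian field, independent of $\sY_0$, with covariance
\begin{equation}\label{eq:cov}
\E\big[\sZ_t(G)\sZ_{t'}(G')\big]=m\int_0^{t\wedge t'}\!\!\int_{\R^d}\rho_s(1-\rho_s)\,\nabla\cS_{t-s}G\cdot\varSigma\nabla\cS_{t'-s}G'\dd z\dd s .
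\end{equation}
If $\EE[\omega^i]<\infty$ for all $i$, the convergence holds in $D([0,T],\Sch')$ for every $T$.
\end{theorem}

We use the ergodic theorem in the following standard form; see, e.g., \cite[Section 3]{Fa22}. Let $\Lambda_r:=[-r,r]^d\cap\Z^d$, and let $\mathscr C$ be the class of continuous $F$ with $|F(z)|\le C(1+|z|)^{-d-1}$ for some $C$. If $f\in L^1(\cP)$, then a.s.
\begin{equation}\label{eq:erg}
\sup_{r\ge1}\frac1{r^{d}}\sum_{x\in\Lambda_r}|f_x|<\infty,\qquad
\frac1{N^d}\sum_xf_xF_N(x)\to\EE[f]\int F\quad\text{for all }F\in\mathscr C .
\end{equation}
The first bound controls the tails of the sums. One may also multiply $F$ by the indicator of a box or of its complement. We apply \eqref{eq:erg} to countably many $f$ only, so that exceptional sets never depend on test functions or initial data. Constants $C$ may depend on the environment, on $T$ and on test functions, but not on $N$.

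For continuous $\bar\rho$, the laws $\nu_N=\bigotimes_x\mathrm{Binomial}(\alpha_x,\bar\rho(x/N))$ satisfy the hypotheses of both theorems, by \eqref{eq:erg} and Lindeberg's theorem. In this case $\sY_0(G)$ is centered Gaussian with variance $m\int G^2\bar\rho(1-\bar\rho)$.

\subsection{Duality}

For functions on $\Z^d$ let $\nabla_iu(x):=u(x+e_i)-u(x)$ and
\[
\langle u,w\rangle_N:=\frac1{N^d}\sum_x\alpha_xu(x)w(x),\qquad
\cE_N(u):=\frac{N^2}{N^{d}}\sum_{x,i}\omega^i_x\big(\nabla_iu(x)\big)^2 ,
\]
and put $\|u\|_{p,N}^p:=\langle|u|^p,1\rangle_N$. Let $S^N_t$ be the semigroup of $X_{tN^2}$, with generator $A_N=N^2A$, and let $R^N:=(1-A_N)^{-1}$.

We recall some standard facts \cite{KLW}. The operators $S^N_t$ and $R^N$ preserve positivity, are symmetric for $\langle\cdot,\cdot\rangle_N$, and are contractions of $\ell^p(\alpha)$ for $p=1,2,\infty$. Their Dirichlet form is $\cE_N$, and its domain is the closure of the finitely supported functions. By the spectral theorem,
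\begin{equation}\label{eq:spec}
\begin{gathered}
2\int_0^t\cE_N(S^N_su)\dd s=\|u\|_{2,N}^2-\|S^N_tu\|_{2,N}^2,\\
\cE_N(S^N_tu)\le t^{-1}\|u\|_{2,N}^2,\qquad \|A_NS^N_tu\|_{2,N}\le t^{-1}\|u\|_{2,N}.
\end{gathered}
\end{equation}

Write $\theta_t(x):=\eta_{tN^2}(x)/\alpha_x\in[0,1]$, so that $\sX^N_t(G)=\langle\theta_t,G_N\rangle_N$. The duality relation, which we check in Appendix \ref{app:ladder} for every environment, is
\begin{equation}\label{eq:dual}
\E_\eta[\theta_t(x)]=S^N_t(\eta/\alpha)(x).
\end{equation}

\subsection{Strategy of the proof}

\subsubsection{Mild solution representation}

As in \cite{Na,Fa07,FRS}, we split the density field into its conditional mean and a stochastic convolution. Let
\[
c^i(\theta,x):=\theta(x)\big(1-\theta(x+e_i)\big)+\theta(x+e_i)\big(1-\theta(x)\big)\in[0,1].
\]

\begin{lemma}[Mild solution]\label{le:mild}
Fix an environment in which the walk does not explode. To each deterministic measurable family $g=(g_s)_{s\le T}$ with $\int_0^T\cE_N(g_s)\dd s<\infty$ there corresponds a square-integrable martingale $I^N[g]$. It is linear in $g$, starts at $0$, has jumps bounded by $2N^{-d/2}\sup_s\|g_s\|_\infty$, and satisfies
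\begin{equation}\label{eq:qv}
\langle I^N[g]\rangle_t=\int_0^t\frac{N^2}{N^d}\sum_{x,i}\omega^i_x\big(\nabla_ig_s(x)\big)^2c^i(\theta_s,x)\dd s\le\int_0^t\cE_N(g_s)\dd s .
\end{equation}
For $u\in\ell^1(\alpha)$ and $w=R^Nu$,
\begin{align}
\langle\theta_t,u\rangle_N&=\langle\theta_0,S^N_tu\rangle_N+N^{-d/2}I^N_t[S^N_{t-\cdot}u],\label{eq:mild}\\
\langle\theta_t,w\rangle_N&=\langle\theta_0,w\rangle_N+\int_0^t\langle\theta_s,w-u\rangle_N\dd s+N^{-d/2}I^N_t[w].\label{eq:dynkin}
\end{align}
\end{lemma}

The proof is in Appendix \ref{app:ladder}. From \eqref{eq:spec}, \eqref{eq:qv} and \eqref{eq:mild} we get, for every $\eta$ and $t$,
\begin{equation}\label{eq:var}
\mathrm{Var}_\eta\Big(\sum_xu(x)\eta_t(x)\Big)\le\frac12\sum_x\alpha_xu(x)^2 .
\end{equation}

\subsubsection{From harmonic coordinates to the particle system}

In view of \eqref{eq:mild}, the task is to homogenize $S^N_t$. When $\omega$ is not integrable, the energy $\cE_N(G_N)$ of a smooth function diverges. This rules out the usual cut-off and two-scale expansion arguments.

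We use instead the test functions $G(\Phi(x)/N)$, where $\Phi$ denotes the harmonic coordinates. Composition with harmonic coordinates is a classical device; see \cite{Ko,OZ}. The difficulty here is that $\Phi(x)-x$ is only known to be sublinear on average. A priori, $G(\Phi/N)$ could have infinite support and carry much energy far from the origin. We exclude this in Proposition \ref{pr:erg} by means of the mass transport principle \cite{BLPS}. The matching lower bound on the energy comes from the classical dual variational principle \cite{JKO}, used with bounded currents only. The same lower bound gives part (b) of Theorem \ref{th:hdl}.

This argument also yields strong convergence of gradients. Together with a one-block estimate, that identifies the limit of \eqref{eq:qv} and leads to Theorem \ref{th:clt}.

\section{Quenched homogenization and invariance principle}\label{sec:hom}

Under \eqref{FC}, Lemma \ref{le:Phi} below provides an $\R^d$-valued cocycle $\Phi$ such that $\xi\cdot\Phi$ is the minimizer in \eqref{eq:a}. Put $V^i:=\Phi(e_i)$, so that $\nabla_i\Phi(x)=V^i_x$. Put also $h^i:=\omega^i|V^i|^2\in L^1(\cP)$. For $u:\Z^d\to\R$ and $G\in\Sch$ define
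\[
\cD_N(u,G):=\frac1{N^d}\sum_{x,i}\omega^i_x\Big(N\nabla_iu(x)-\nabla G(\tfrac xN)\cdot V^i_x\Big)^2 .
\]
Then $\cD_N^{1/2}$ is a seminorm in the pair $(u,G)$, and $\cD_N(u,0)=\cE_N(u)$. By \eqref{eq:erg},
\begin{equation}\label{eq:D0}
\cD_N(0,G)\to\cE(G):=\int\nabla G\cdot a\nabla G .
\end{equation}

\begin{theorem}[Quenched homogenization]\label{th:hom}
The following holds for $\cP$-a.e.\ environment.
\begin{enumerate}
\item[(a)] Under \eqref{FC} the walk does not explode. For $G\in\Sch$, $F:=G-\cA G$, $t>0$ and $p=1,2$,
\begin{align}
\|R^NF_N-G_N\|_{p,N}+\cD_N(R^NF_N,G)&\to0,\label{eq:res}\\
\|S^N_tG_N-(\cS_tG)_N\|_{p,N}+\cD_N(S^N_tG_N,\cS_tG)&\to0.\label{eq:semi}
\end{align}
\item[(b)] If \eqref{FC} fails, then $\|S^N_tG_N\|_{2,N}\to0$ for all $t>0$ and $G\in\mathscr C$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Quenched invariance principle under first moments]\label{th:qip}
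Let $d\ge1$ and suppose, besides Assumption \ref{ass}, that $\EE[\omega^i]<\infty$ for all $i$. Then, for $\cP$-a.e.\ environment and $X_0=0$, the process $(X_{tN^2}/N)_{t\ge0}$ converges weakly in $D([0,\infty),\R^d)$ to a Brownian motion with covariance matrix $\varSigma$.
\end{theorem}

Theorem \ref{th:qip} is not used for the particle system. For the fluctuations we need the following consequence of Theorem \ref{th:hom}, proved in Appendix \ref{app:aux}. We identify a function $u_N$ on $\Z^d$ with the step function $z\mapsto u_N(\lfloor Nz\rfloor)$ on $\R^d$.

\begin{corollary}\label{co:strong}
Assume \eqref{FC}. For $\cP$-a.e.\ environment and all $t,r>0$,
\begin{equation}\label{eq:far}
\lim_{R\to\infty}\limsup_{N\to\infty}\big\langle\ind_{\Lambda_{rN}},S^N_t\ind_{\Lambda_{RN}^c}\big\rangle_N=0 .
\end{equation}
Moreover, if deterministic configurations $\zeta^N$ are consistent with $\bar\rho$, then $S^N_t(\zeta^N/\alpha)\to\rho_t$ in $L^1_{\rm loc}(\R^d)$.
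\end{corollary}

\subsection{Cocycles and harmonic coordinates}

The first lemma turns the well-known sublinearity on average (cf.\ \cite{SS,ADS}) into a pointwise bound for pairs of sites. We write $\av_\Lambda$ for the average over a finite set $\Lambda$.

\begin{lemma}\label{le:cocycle}
Let $\chi$ be a real or vector-valued cocycle with mean zero.
\begin{enumerate}
\item[(i)] For every $\delta>0$ we can write $\chi(x)=f_x-f+\chi'(x)$, where $f\in L^1(\cP)$ and $\chi'$ is a cocycle with $\sum_i\EE|\chi'(e_i)|\le\delta$.
\item[(ii)] For every $\eps>0$ there is an a.s.\ finite random variable $K\ge0$ such that a.s.
\begin{equation}\label{eq:twopoint}
|\chi(x)-\chi(y)|\le\eps|x-y|+K_x+K_y\qquad\text{for all }x,y\in\Z^d .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $f:=-\av_{\Lambda_\ell}\chi$. The cocycle identity gives $\chi'(x)=\av_{y\in\Lambda_\ell}\chi(x)\circ\tau_y$. This tends to $0$ in $L^1(\cP)$ as $\ell\to\infty$, by the mean ergodic theorem.

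(ii) With $\chi'$ as in (i), put $g:=\sum_i|\chi'(e_i)|$, $b_k:=2^k\av_{x\in\Lambda_{2^k}}g_x$ and $\bar\chi_k:=\av_{\Lambda_{2^k}}\chi'$. The $\ell^1$ Poincar\'e inequality on boxes gives $\av_{\Lambda_{2^k}}|\chi'-\bar\chi_k|\le C_db_k$. Hence also $|\bar\chi_{k-1}-\bar\chi_k|\le C_db_k$, and
\[
\av_{\Lambda_{2^k}}|\chi'|\le|\bar\chi_0|+C_d\sum_{j\le k}b_j .
\]
By the ergodic theorem, $\lim_k2^{-k}b_k\le\delta$ and the averages of $|f_x-f|$ stay bounded. Since $\delta$ is arbitrary, $r^{-1}\av_{\Lambda_r}|\chi|\to0$ a.s. Therefore
\[
K:=\sup_{r\in\N}\Big(2^d\av_{\Lambda_r}|\chi|-\frac{\eps r}2\Big)^+
\]
is a.s.\ finite. Let $x\ne y$ and $r:=|x-y|_\infty$. The set $(x+\Lambda_r)\cap(y+\Lambda_r)$ has at least $2^{-d}|\Lambda_r|$ points. Averaging $|\chi(x)-\chi(y)|\le|\chi(y')-\chi(x)|+|\chi(y')-\chi(y)|$ over $y'$ in this set gives \eqref{eq:twopoint}.
\end{proof}

Let $H$ be the Hilbert space of random vectors $v=(v^1,\dots,v^d)$ with $\|v\|_H^2:=\sum_i\EE[\omega^i(v^i)^2]<\infty$. A \emph{current} is a bounded random vector $J$ with $\sum_i(J^i-J^i_{-e_i})=0$ a.s. Since $1/\omega^i$ is integrable, we have $H\subset L^1(\cP)$, and $J/\omega:=(J^i/\omega^i)_i$ belongs to $H$. Set
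\[
\kappa:=\sup\big\{|\EE J|:\ J\text{ is a current},\ \|J/\omega\|_H\le1\big\}.
\]

\begin{lemma}[Harmonic coordinates]\label{le:Phi}
Condition \eqref{FC} holds if and only if $\kappa<\infty$. In that case there is an $\R^d$-valued cocycle $\Phi$ with $\EE\Phi(x)=x$ and $A\Phi=0$ such that $\xi\cdot\Phi$ attains the infimum in \eqref{eq:a} for every $\xi$. The matrix $a=\sum_i\EE[\omega^i\,\Phi(e_i)\otimes\Phi(e_i)]$ is positive-definite. Moreover, there are currents $J^{(n,k)}$, $n\in\N$, $1\le k\le d$, such that, as $n\to\infty$,
\begin{equation}\label{eq:Jn}
\EE J^{(n,k)}\to ae_k,\qquad \big\langle J^{(n,k)}/\omega,J^{(n,l)}/\omega\big\rangle_H\to a_{kl}.
\end{equation}
\end{lemma}

\begin{proof}
For a current $J$ and $f\in L^1(\cP)$, stationarity gives $\sum_i\EE[J^i(f_{e_i}-f)]=0$. Let $\Psi$ be a cocycle of slope $\xi$. Applying Lemma \ref{le:cocycle}(i) to $\Psi(x)-\xi\cdot x$ and letting $\delta\to0$, we get
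\begin{equation}\label{eq:divcurl}
\sum_i\EE[J^i\,\Psi(e_i)]=\xi\cdot\EE J .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{FC} implies $\kappa<\infty$.

Conversely, let $\kappa<\infty$, and let $W$ be the closure in $H$ of $\{J/\omega: J\text{ is a current}\}$. By the Riesz theorem there is a unique $v=v(\xi)\in W$, linear in $\xi$, such that $\EE[v\cdot J]=\xi\cdot\EE J$ for all currents $J$. Constant currents give $\EE v=\xi$. For bounded $g$ and $i\ne j$, consider the current with $J^i=g-g_{-e_j}$, $J^j=g_{-e_i}-g$ and all other components zero. It has mean zero, and as $g$ is arbitrary we obtain
\[
v^i+v^j_{e_i}=v^j+v^i_{e_j}.
\]
Summing $v$ along lattice paths thus defines a cocycle of slope $\xi$. By linearity it has the form $\xi\cdot\Phi$. In particular \eqref{FC} holds.

If $\Psi$ is another cocycle of slope $\xi$ with finite energy, then $(\Psi(e_i))_i-v$ is orthogonal to $W$ by \eqref{eq:divcurl}. Hence $\xi\cdot\Phi$ is the minimizer. By the Cauchy--Schwarz inequality, $\xi\cdot a\xi\ge\sum_i\xi_i^2/\EE[1/\omega^i]$.

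Choose currents with $J^{(n,k)}/\omega\to v(e_k)$ in $H$ and a.s. Then \eqref{eq:Jn} follows from $e_l\cdot\EE J^{(n,k)}=\langle v(e_l),J^{(n,k)}/\omega\rangle_H$. The divergence condition passes to the a.s.\ limit and gives $\sum_{y\sim0}\omega_{0y}\Phi(y)=0$. By stationarity, $A\Phi=0$.
\end{proof}

\subsection{An ergodic theorem in harmonic coordinates}

In this subsection we assume \eqref{FC} and put $\chi(x):=\Phi(x)-x$.

\begin{proposition}\label{pr:erg}
Let $0\le f\in L^1(\cP)$. Then a.s.
\begin{equation}\label{eq:proper}
\limsup_{r\to\infty}\frac1{r^d}\sum_{x:\,|\Phi(x)|\le r}f_x\le C_d\,\EE[f],
\end{equation}
and, for all $F\in C_c(\R^d)$,
\begin{equation}\label{eq:ergPhi}
\frac1{N^d}\sum_{x\in\Z^d}f_x\,\big|F(\Phi(x)/N)-F(x/N)\big|\to0 .
\end{equation}
\end{proposition}

\begin{proof}
Take $K$ from Lemma \ref{le:cocycle} with $\eps=1/2$, and choose $M$ with $\cP(K\le M)>0$. The set $\cG:=\{y:K_y\le M\}$ is a.s.\ non-empty by ergodicity. By \eqref{eq:twopoint},
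\begin{equation}\label{eq:good}
|y|\le2\big(|\Phi(y)|+K+M\big),\qquad y\in\cG .
\end{equation}
So, for each $x$, the function $y\mapsto|\Phi(y)-\Phi(x)|$ has a finite non-empty set of minimizers in $\cG$. Let $\mathsf p(x)$ be the lexicographically smallest one. This rule commutes with translations. Hence $g:=\sum_{x:\,\mathsf p(x)=0}f_x$ satisfies $g_y=\sum_{x:\,\mathsf p(x)=y}f_x$, and
\[
\EE[g]=\sum_x\EE\big[f_x\ind_{\{\mathsf p(x)=0\}}\big]=\sum_x\EE\big[f\,\ind_{\{\mathsf p(0)=-x\}}\big]=\EE[f].
\]
Fix $y_0\in\cG$. If $|\Phi(x)|\le r$, then
\[
|\Phi(\mathsf p(x))|\le|\Phi(x)|+|\Phi(y_0)-\Phi(x)|\le2r+|\Phi(y_0)| .
\]
By \eqref{eq:good}, once $r$ is large we have $|\mathsf p(x)|\le5r$ for all such $x$. The sum in \eqref{eq:proper} is then at most $\sum_{y\in\Lambda_{5r}}g_y$. The ergodic theorem for $g$ gives \eqref{eq:proper}.

Now let $F$ vanish outside the ball of radius $R$. Take $K$ for an arbitrary rational $\eps\in(0,1/2]$, and let $M\in\N$. By \eqref{eq:erg} and \eqref{eq:proper}, the sites with $K_x>M$ contribute at most $C\,\EE[f\ind_{\{K>M\}}]$ to the upper limit in \eqref{eq:ergPhi}. For large $N$, a site with $K_x\le M$ and a non-zero summand satisfies $|x|\le3RN$ and $|\chi(x)|\le4\eps RN$, by \eqref{eq:twopoint}. These sites contribute at most $C\,\EE[f]\sup_{|z-z'|\le4\eps R}|F(z)-F(z')|$. Here $C$ depends only on $d$ and $F$. Let $M\to\infty$ and then $\eps\to0$.
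\end{proof}

\begin{corollary}\label{co:recovery}
A.s., for every $G\in C_c^\infty(\R^d)$, the function $w_N:=G(\Phi(\cdot)/N)$ has finite support, and $\|w_N-G_N\|_{2,N}+\cD_N(w_N,G)\to0$.
\end{corollary}

\begin{proof}
The support is finite by \eqref{eq:proper} with $f=1$. The norm tends to zero by \eqref{eq:ergPhi} with $f=\alpha_0$. By \eqref{eq:ergPhi} with $f=h^i$, we may replace $\nabla G(x/N)$ by $\nabla G(\Phi(x)/N)$ in $\cD_N(w_N,G)$. Let $G$ be supported in the ball of radius $R$, and let $M\in\N$. We use Taylor's formula when $|V^i_x|\le M$ and the Lipschitz bound otherwise. This gives
\begin{multline*}
\omega^i_x\Big(N\nabla_iw_N(x)-\nabla G\big(\tfrac{\Phi(x)}N\big)\cdot V^i_x\Big)^2\\
\le C\,h^i_x\Big(\frac{M^2}{N^2}+\ind_{\{|V^i_x|>M\}}\Big)\Big(\ind_{\{|\Phi(x)|\le RN\}}+\ind_{\{|\Phi(x+e_i)|\le RN\}}\Big).
\end{multline*}
Apply \eqref{eq:proper} to $h^i$, to $h^i\ind_{\{|V^i|>M\}}$, and to their translates by $-e_i$. We get $\limsup_N\cD_N(w_N,G)\le C\sum_i\EE[h^i\ind_{\{|V^i|>M\}}]$, which vanishes as $M\to\infty$.
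\end{proof}

\subsection{Proof of Theorem \ref{th:hom}}

We first prove a lower bound on the energy. It does not use \eqref{FC}.

\begin{lemma}\label{le:lower}
Fix a countable family of currents. The following holds a.s. Every sequence with $\sup_N(\|u_N\|_\infty+\cE_N(u_N))<\infty$ is relatively compact in $L^1_{\rm loc}(\R^d)$. If a uniformly bounded sequence $u_N$ converges to $u$ in $L^1_{\rm loc}$ along a subsequence, then along that subsequence
\begin{equation}\label{eq:weak}
\langle u_N,F_N\rangle_N\to m\int uF,\qquad F\in\mathscr C .
\end{equation}
Moreover, for finitely many currents $J^{(k)}$ of the family and $\phi_k\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:lower}
\liminf\cE_N(u_N)\ge-2\sum_k\int u\ \EE J^{(k)}\cdot\nabla\phi_k-\sum_{k,l}\big\langle J^{(k)}/\omega,J^{(l)}/\omega\big\rangle_H\int\phi_k\phi_l .
\end{equation}
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality,
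\[
N^{1-d}\sum_{x\in\Lambda_{rN}}|\nabla_iu_N(x)|\le\cE_N(u_N)^{1/2}\Big(N^{-d}\sum_{x\in\Lambda_{rN}}1/\omega^i_x\Big)^{1/2}.
\]
So the step functions are locally bounded in $BV$, which gives compactness.

For $f\in L^1(\cP)$, the functions $z\mapsto f_{\lfloor Nz\rfloor}$ are locally uniformly integrable, by \eqref{eq:erg} for $|f|\ind_{\{|f|>M\}}$, $M\in\N$. They therefore converge weakly in $L^1_{\rm loc}$ to $\EE f$. Since $u_N$ is uniformly bounded and converges locally in measure,
\[
N^{-d}\sum_xf_x\,u_N(x)F_N(x)\to\EE[f]\int uF,\qquad F\in\mathscr C .
\]
The choice $f=\alpha_0$ gives \eqref{eq:weak}. For a current $J$ of the family and $\phi\in C_c^\infty$, summation by parts and the divergence condition give
\[
\frac N{N^{d}}\sum_{x,i}\phi_N(x)J^i_x\nabla_iu_N(x)=-\frac1{N^d}\sum_{x,i}u_N(x)J^i_{x-e_i}\,N\nabla_i\phi_N(x-e_i)\to-\int u\ \EE J\cdot\nabla\phi .
\]
Now use $\omega^i_xp^2\ge2pq-q^2/\omega^i_x$ with $p=N\nabla_iu_N(x)$ and $q=\sum_k\phi_k(x/N)(J^{(k)})^i_x$. Summing over $x,i$ and applying \eqref{eq:erg} to the last term gives \eqref{eq:lower}.
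\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hom}(a)]
\emph{Step 1: resolvents.} Let $G\in C_c^\infty$ and $u_N:=R^NF_N$. Consider the form $Q_N:=\|\cdot\|_{2,N}^2+\cE_N$ and the number
\[
Q:=m\int G^2+\cE(G)=m\int FG .
\]
We have $Q_N(u_N,w)=\langle F_N,w\rangle_N$ for all $w$ in the form domain. In particular $Q_N(u_N)\le\|F_N\|_{2,N}^2$. Also $\|u_N\|_\infty\le\|F\|_\infty$. By Lemma \ref{le:lower}, we can choose a subsequence which realizes $\limsup Q_N(u_N)$ and along which $u_N\to u$ in $L^1_{\rm loc}$.

Apply \eqref{eq:lower} with $J^{(n,k)}$ and $\phi_k=\partial_kG$, and let $n\to\infty$. By \eqref{eq:Jn},
\[
\liminf\cE_N(u_N)\ge-2m\int u\,\cA G-\cE(G).
\]
Moreover, $\|u_N\|_{2,N}^2\ge2\langle u_N,G_N\rangle_N-\|G_N\|_{2,N}^2$. Insert both bounds in the identity $Q_N(u_N)=2\langle F_N,u_N\rangle_N-\|u_N\|_{2,N}^2-\cE_N(u_N)$. With \eqref{eq:weak} this yields
\[
\limsup Q_N(u_N)\le2m\int u\,(F-G+\cA G)+Q=Q .
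\]
The function $w_N$ of Corollary \ref{co:recovery} has finite support, so it lies in the form domain. That corollary and \eqref{eq:D0} give $Q_N(w_N)\to Q$ and $\langle F_N,w_N\rangle_N\to Q$. Hence
\[
Q_N(u_N-w_N)=Q_N(u_N)-2\langle F_N,w_N\rangle_N+Q_N(w_N)\to0 .
\]
This proves \eqref{eq:res} for $p=2$ and $G\in C_c^\infty$. The map
\[
G\mapsto\limsup_N\big(\|R^NF_N-G_N\|_{2,N}^2+\cD_N(R^NF_N,G)\big)^{1/2}
\]
is a seminorm on $\Sch$, bounded by $C\|G\|_{H^2(\R^d)}$. It vanishes on $C_c^\infty$, hence on $\Sch$.

\emph{Step 2: semigroups.} The operator $\mathcal R:=(1-\cA)^{-1}$ is a bijection of $\Sch$. By Step 1 and induction, $\|P(R^N)G_N-(P(\mathcal R)G)_N\|_{2,N}\to0$ for every polynomial $P$. We have $S^N_t=\psi(R^N)$ and $\cS_t=\psi(\mathcal R)$, where $\psi(\lambda)=e^{t(1-1/\lambda)}$ is continuous on $[0,1]$. Uniform approximation of $\psi$ by polynomials gives $\|S^N_tG_N-(\cS_tG)_N\|_{2,N}\to0$.

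Let $v_N:=S^N_tG_N-R^N(\cS_tF)_N$. Then $\|v_N\|_{2,N}\to0$, and $\|A_Nv_N\|_{2,N}$ is bounded by \eqref{eq:spec}. Hence $\cE_N(v_N)=-\langle v_N,A_Nv_N\rangle_N\to0$. Together with \eqref{eq:res} for $\cS_tG$, this proves \eqref{eq:semi} for $p=2$.

\emph{Step 3: $p=1$.} Let $(B^N,\mathcal B)$ be $(R^N,\mathcal R)$ or $(S^N_t,\cS_t)$. For $0\le\phi\in C_c^\infty$ put $v_N:=B^N\phi_N-(\mathcal B\phi)_N$. Then
\[
\|v_N\|_{1,N}=\langle v_N,1\rangle_N+2\|v_N^-\|_{1,N}.
\]
The first term has non-positive upper limit, because $B^N$ is an $\ell^1(\alpha)$ contraction and $\int\mathcal B\phi=\int\phi$. The second tends to zero: on $\Lambda_{rN}$ use $\|v_N\|_{2,N}\to0$, and outside use $v_N^-\le(\mathcal B\phi)_N$. Thus the seminorm $\phi\mapsto\limsup\|v_N\|_{1,N}$ vanishes on non-negative elements of $C_c^\infty$, and these span $C_c^\infty$. It is bounded by $2m\|\phi\|_{L^1}$, so it vanishes on $\Sch$.

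\emph{Step 4: no explosion.} Let $f$ be the quenched probability that the walk started at $0$ explodes by time $1$. Then $f_x\le1-S^N_11(x)$. For $0\le\phi\in C_c^\infty$, symmetry and Step 3 give
\[
N^{-d}\sum_x\alpha_xf_x\phi_N(x)\le\langle\phi_N,1\rangle_N-\langle S^N_1\phi_N,1\rangle_N\to0 .
\]
By \eqref{eq:erg}, $\EE[\alpha_0f]=0$. So a.s.\ $f_x=0$ for all $x$, and the Markov property excludes explosion at any time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hom}(b)]
By Lemma \ref{le:Phi}, $\kappa=\infty$. So there are currents $J^{(n)}$ such that $\|J^{(n)}/\omega\|_H\to0$ and $\EE J^{(n)}$ converges to a unit vector $\xi$. By \eqref{eq:spec}, the sequence $u_N:=S^N_{2t}G_N$ is uniformly bounded and has bounded energy. Let $u$ be a subsequential limit in $L^1_{\rm loc}$. Since $\alpha\ge1$, Fatou's lemma gives $u\in L^2(\R^d)$.

Apply \eqref{eq:lower} with $J^{(n)}$ and $\lambda\phi$, where $\lambda\in\R$ and $\phi\in C_c^\infty$, and let $n\to\infty$. We get
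\[
-2\lambda\int u\ \xi\cdot\nabla\phi\le\sup_N\cE_N(u_N)<\infty\qquad\text{for all }\lambda\in\R .
\]
So $u$ is invariant under translations in direction $\xi$. Being in $L^2$, it vanishes. By \eqref{eq:weak}, $\|S^N_tG_N\|_{2,N}^2=\langle u_N,G_N\rangle_N\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:qip}}

Here $\omega$ is integrable. Thus \eqref{FC} holds, as one sees by taking $\Psi(x)=\xi\cdot x$, and the walk does not explode. Let $\mathtt P$ be the joint law of the environment, sampled from $m^{-1}\alpha_0\cP$, and of the walk started at $0$. Write $\mathtt E$ for its expectation.

Under $\mathtt P$ the process $\sigma_t:=\tau_{X_t}\sigma$ is stationary and reversible, by detailed balance. It is also ergodic: all transition probabilities of the walk are positive, so an invariant set is translation invariant up to a null set.

The next lemma combines the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ} with the dyadic truncation used for capacitary inequalities by Maz'ya \cite{Ma}. It assumes no integrability of $U$ itself.

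\begin{lemma}\label{le:path}
Let $U\ge0$ be an a.s.\ finite function of the environment such that
\[
\mathfrak e(U):=\sum_i\EE\big[\omega^i(U_{e_i}-U)^2\big]<\infty .
\]
Then $T^{-1/2}\sup_{t\le T}U(\sigma_t)\to0$ as $T\to\infty$, $\mathtt P$-a.s.
\end{lemma}

\begin{proof}
For bounded $g$ let $\mathcal Lg:=\alpha_0^{-1}\sum_{y\sim0}\omega_{0y}(g_y-g)$, which is $\mathtt P$-integrable. The martingale
\[
M_t:=g(\sigma_t)-g(\sigma_0)-\int_0^t\mathcal Lg(\sigma_s)\dd s
\]
satisfies $\mathtt E[M_T^2]=2T\mathfrak e(g)/m$. Let $\hat M$ be the same functional of the path reversed at time $T$. It has the same law as $M$. For each $t\le T$ we have a.s.
\[
2\big(g(\sigma_t)-g(\sigma_0)\big)=M_t+\hat M_{T-t}-\hat M_T .
\]
By right-continuity and Doob's inequality, there is a deterministic constant $C$ such that
\begin{equation}\label{eq:LZ}
\mathtt E\Big[\sup_{t\le T}|g(\sigma_t)-g(\sigma_0)|^2\Big]\le C\,T\,\mathfrak e(g).
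\end{equation}

Fix $\delta>0$ and let $g^{(k)}:=(U\vee\delta2^k)\wedge\delta2^{k+1}$ for $k\in\N$. The truncation intervals do not overlap, so $\sum_k\mathfrak e(g^{(k)})\le\mathfrak e(U)$. On the event
\[
B_k:=\Big\{U(\sigma_0)\le\delta2^k,\ \sup_{t\le4^k}U(\sigma_t)>\delta2^{k+1}\Big\}
\]
the process $g^{(k)}(\sigma_t)$ moves by $\delta2^k$ before time $4^k$. By \eqref{eq:LZ} and Chebyshev's inequality, $\mathtt P(B_k)\le C\delta^{-2}\mathfrak e(g^{(k)})$, which is summable in $k$. Since $U(\sigma_0)<\infty$, the Borel--Cantelli lemma gives a.s.\ $\sup_{t\le4^k}U(\sigma_t)\le\delta2^{k+1}$ for all large $k$. As $\delta$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:qip}]
The martingale part is standard; see \cite[Section 3.2]{An}. Since $A\Phi=0$, the process $\Phi(X_t)$ is a local martingale. Its predictable covariation is $\int_0^tq(\sigma_s)\dd s$, where
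\[
q:=\alpha_0^{-1}\sum_{y\sim0}\omega_{0y}\,\Phi(y)\otimes\Phi(y),\qquad \mathtt E[q(\sigma_0)]=\varSigma .
\]
Birkhoff's theorem gives $N^{-2}\int_0^{tN^2}q(\sigma_s)\dd s\to t\varSigma$ a.s. The same argument with a factor $\ind_{\{|\Phi(y)|>M\}}$ in $q$, and $M\to\infty$, gives the Lindeberg condition. By the martingale invariance principle \cite{He}, for a.e.\ environment $\Phi(X_{tN^2})/N$ converges weakly to a Brownian motion with covariance $\varSigma$.

It remains to control $\chi(x)=\Phi(x)-x$ along the path. Fix a rational $\eps\in(0,1/2]$ and take $K$ from Lemma \ref{le:cocycle}. Choose $M$ such that $\cG:=\{y:K_y\le M\}$ is a.s.\ non-empty. Define
\[
U:=\sup_{y\in\cG}\big(|\chi(y)|-\eps|y|\big)^+,\qquad\text{so that}\qquad U_x=\sup_{y\in\cG}\big(|\chi(y)-\chi(x)|-\eps|y-x|\big)^+ .
\]
By \eqref{eq:twopoint}, $U\le K+M<\infty$. The two suprema run over the same set, so
\[
|U_{e_i}-U|\le|\chi(e_i)|+\eps\le|V^i|+2 .
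\]
Since $h^i$ and $\omega^i$ are integrable, $\mathfrak e(U)<\infty$, and Lemma \ref{le:path} applies.

Fix $y_0\in\cG$ and put $C_0:=|\chi(y_0)|+|y_0|$. The formula for $U_x$ gives $|\chi(x)|\le\eps|x|+U_x+C_0$. Using $|x|\le|\Phi(x)|+|\chi(x)|$, we obtain $|\chi(x)|\le2\eps|\Phi(x)|+2U_x+2C_0$ for all $x$. Hence, for a.e.\ environment and almost every path,
\[
\sup_{t\le TN^2}\frac{|\chi(X_t)|}N\le2\eps\sup_{t\le TN^2}\frac{|\Phi(X_t)|}N+o(1).
\]
The supremum on the right is tight under the quenched law, and $\eps$ is arbitrary. So the left-hand side tends to zero in quenched probability, which completes the proof.
\end{proof}

\section{Proof of the hydrodynamic limit}\label{sec:hdl}

From now on we fix an environment for which Theorem \ref{th:hom}, Corollary \ref{co:strong} and the required instances of \eqref{eq:erg} hold. We use Mitoma's theorem \cite{Mi}: processes in $D([0,T],\Sch')$ converge weakly if their finite-dimensional distributions converge and their evaluations at each $G\in\Sch$ are tight in $D([0,T],\R)$.

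\subsection{Tightness}

\begin{proposition}\label{pr:tight}
Assume \eqref{FC}. For all $G\in\Sch$ and $T>0$ there is $C$ such that, for all $\delta>0$,
\[
\limsup_{N\to\infty}\ \sup_\eta\ \E_\eta\Big[\sup_{s,t\le T,\ |t-s|\le\delta}\big|\sX^N_t(G)-\sX^N_s(G)\big|\Big]\le C\delta .
\]
\end{proposition}

\begin{proof}
As in \cite{GJ}, we correct the test function by the resolvent. Let $F=G-\cA G$ and $u_N=R^NF_N$. By \eqref{eq:dynkin} and $0\le\theta\le1$, the inner supremum is at most
\[
2\|u_N-G_N\|_{1,N}+2\delta\|F_N\|_{1,N}+2N^{-d/2}\sup_{t\le T}|I^N_t[u_N]| .
\]
The first term vanishes by \eqref{eq:res}. By Doob's inequality and \eqref{eq:qv},
\[
\E_\eta\sup_{t\le T}|I^N_t[u_N]|^2\le4T\cE_N(u_N)\le4T\|F_N\|_{2,N}^2\le C .\qedhere
\]
\end{proof}

\subsection{Convergence of finite-dimensional distributions}

\begin{proof}[Proof of Theorem \ref{th:hdl}]
(a) Non-explosion is part of Theorem \ref{th:hom}. For fixed $t$, \eqref{eq:dual}, \eqref{eq:var} and \eqref{eq:semi} give
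\[
\sup_\eta\E_\eta\big|\sX^N_t(G)-\sX^N_0(\cS_tG)\big|\le N^{-d/2}\|G_N\|_{2,N}+\|S^N_tG_N-(\cS_tG)_N\|_{1,N}\to0 .
\]
For $t\le T$ we have $|\cA\cS_tG(z)|\le C(1+|z|)^{-d-1}$. Hence $t\mapsto\sX^N_0(\cS_tG)$ is Lipschitz on $[0,T]$, uniformly in $N$ and $\eta$. Apply the last display on a grid of mesh $\delta$, use Proposition \ref{pr:tight} between grid points, and let $\delta\to0$. This proves \eqref{eq:uniform}.

For consistent initial laws, $\sX^N_0(\cS_tG)\to m\int\bar\rho\,\cS_tG=m\int\rho_tG$ in probability. By the Lipschitz bound this convergence is uniform in $t\le T$. So $\sX^N_t(G)\to m\int\rho_tG$ uniformly on $[0,T]$ in probability, and Mitoma's theorem applies.

(b) By \eqref{eq:dual}, the Cauchy--Schwarz inequality and $\eta\le\alpha$,
\[
\E_\eta|\sX^N_t(G)|\le\big\langle\eta/\alpha,S^N_t|G|_N\big\rangle_N\le M^{1/2}\,\big\|S^N_t|G|_N\big\|_{2,N}.
\]
This tends to zero by Theorem \ref{th:hom}(b). The bound applies to the binomial product laws with a continuous, compactly supported profile $\bar\rho\ne0$. A heat equation with any matrix $\varSigma$ conserves the mass of such a profile, so it cannot describe the limit.
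\end{proof}

\section{Proof of the fluctuation theorem}\label{sec:clt}

Assume \eqref{FC}. For $u\in\ell^1(\alpha)$ let $\sY^N_0[u]:=N^{-d/2}\sum_xu(x)(\eta_0(x)-\E_{\nu_N}\eta_0(x))$. By \eqref{eq:var0}, this extends to a linear map from $\ell^2(\alpha)$ to $L^2(\nu_N)$ with $\E_{\nu_N}\sY^N_0[u]^2\le C\|u\|_{2,N}^2$. By \eqref{eq:mild},
\begin{equation}\label{eq:split}
\sY^N_t(G)=\sY^N_0[S^N_tG_N]+\sZ^N_t(G),\qquad \sZ^N_t(G)=I^N_t[S^N_{t-\cdot}G_N].
\end{equation}
Here $\sZ^N_t(G)$ denotes the c\`adl\`ag version $N^{d/2}(\sX^N_t(G)-\E[\sX^N_t(G)\mid\eta_0])$. Theorem \ref{th:clt} follows from Propositions \ref{pr:tightY} and \ref{pr:fdd} and Mitoma's theorem.

\subsection{Tightness}

\begin{proposition}\label{pr:tightY}
Suppose that \eqref{eq:var0} holds and that $\EE[\omega^i]<\infty$ for all $i$. Then, for each $G\in\Sch$, both terms in \eqref{eq:split} are tight in $D([0,T],\R)$ with continuous limit points. Hence so is their sum.
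\end{proposition}

\begin{proof}
By \eqref{eq:erg} for $f=\omega^i$, the function $G_N$ lies in the form domain and $\sup_N\cE_N(G_N)<\infty$. For the first term,
\[
\E_{\nu_N}\int_0^T\Big|\frac{\mathrm d}{\mathrm dt}\sY^N_0[S^N_tG_N]\Big|^2\dd t\le C\int_0^T\|A_NS^N_tG_N\|_{2,N}^2\dd t\le C\cE_N(G_N).
\]
So this term is bounded in $L^2(\nu_N;H^1[0,T])$, and therefore tight in $C[0,T]$.

For $s<t$ we have $\sZ^N_t(G)-\sZ^N_s(G)=I^N_t[g]$ with $g_r=S^N_{t-r}G_N-\ind_{\{r<s\}}S^N_{s-r}G_N$. By the spectral theorem,
\[
\int_0^t\cE_N(g_r)\dd r\le\tfrac12\|S^N_{t-s}G_N-G_N\|_{2,N}^2+(t-s)\cE_N(G_N)\le C(t-s).
\]
The Burkholder--Rosenthal inequality \cite{LLP} states that, for $p\ge2$ and a square-integrable martingale $M$ started at $0$, $\E|M_t|^p\le C_p\,\E[\langle M\rangle_t^{p/2}+\sup_{r\le t}|\Delta M_r|^p]$. It gives
\[
\E|\sZ^N_t(G)-\sZ^N_s(G)|^{12}\le C\big(|t-s|^6+N^{-6d}\big).
\]
Let $\delta_N:=N^{-d-2}$. For $s,t\le T+1$ with $|t-s|\ge\delta_N$, the right-hand side is at most $C|t-s|^2$. By Kolmogorov's criterion, the linear interpolations of $\sZ^N(G)$ along the grid of mesh $\delta_N$ are tight in $C[0,T]$.

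Consider one grid interval. Let $\mathcal N_{x,i}$ be the number of clock rings across the bond $\{x,x+e_i\}$ during it (Appendix \ref{app:ladder}). These are independent Poisson variables with means $N^{-d}\omega^i_x$. Put $O:=\sum_{x,i}N|\nabla_iG_N(x)|\,\mathcal N_{x,i}$. The oscillation of $\sZ^N(G)$ on the interval is at most $N^{-d/2-1}(O+\E O)$. Moreover,
\[
\log\E e^{O}=N^{-d}\sum_{x,i}\omega^i_x\big(e^{N|\nabla_iG_N(x)|}-1\big)\le C .
\]
There are at most $CN^{d+2}$ intervals. By a union bound, $\sZ^N(G)$ and its interpolation are uniformly close in probability.
\end{proof}

\subsection{Convergence of finite-dimensional distributions}

The quadratic variation \eqref{eq:qv} is not linear in the configuration, so we need a local equilibrium statement. Its proof adapts the superexponential one-block estimate of \cite{KOV}. Duality takes the place of the two-blocks estimate.

\begin{lemma}[Local equilibrium]\label{le:loceq}
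Let deterministic configurations $\zeta^N$ be consistent with $\bar\rho$. Let $r,T>0$ and $1\le i\le d$, and let $b_N(s,x)$ be deterministic and measurable with $|b_N|\le1$. Then
\[
\E_{\zeta^N}\bigg|\int_0^T\frac1{N^d}\sum_{x\in\Lambda_{rN}}b_N(s,x)\Big(c^i(\theta_s,x)-2\rho_s(\tfrac xN)\big(1-\rho_s(\tfrac xN)\big)\Big)\dd s\bigg|\to0 .
\]
\end{lemma}

\begin{proof}
Fix $\ell\in\N$. Let $B_x:=x+\Lambda_\ell$, $n_x:=\sum_{y\in B_x}\alpha_y\ge|\Lambda_\ell|$ and $\theta^\ell(x):=n_x^{-1}\sum_{y\in B_x}\eta(y)$. Consider the reversible measure $\mu:=\bigotimes_y\mathrm{Binomial}(\alpha_y,\frac12)$. Let $\mathcal F_x$ be generated by $\theta^\ell(x)$ and the configuration outside $B_x$. Under $\mu$ and given $\mathcal F_x$, the particles in $B_x$ occupy a uniformly chosen subset of the $n_x$ available slots. Hence
\[
u_x(\eta):=c^i(\theta,x)-\frac{2n_x}{n_x-1}\,\theta^\ell(x)\big(1-\theta^\ell(x)\big)
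\]
satisfies $\mu(u_x\mid\mathcal F_x)=0$ and $|u_x|\le1$.

\emph{Step 1: block averages.} By \eqref{eq:dual} and \eqref{eq:var},
\[
\E_{\zeta^N}\big|\theta^\ell_s(x)-\rho_s(\tfrac xN)\big|\le n_x^{-1/2}+\sum_{y\in B_x}\big|S^N_s(\zeta^N/\alpha)(y)-\rho_s(\tfrac xN)\big| .
\]
For $s>0$, the average of the last sum over $x\in\Lambda_{rN}$ tends to zero, by Corollary \ref{co:strong} and the continuity of $\rho_s$. So replacing $c^i-2\rho_s(1-\rho_s)$ by $u_x$ costs at most $C\ell^{-d/2}$ as $N\to\infty$. It thus suffices to show, for fixed $\ell$, that the bounded variables
\[
W_N:=\int_0^T\frac1{N^d}\sum_{x\in\Lambda_{rN}}b_N(s,x)\,u_x(\eta_{sN^2})\dd s
\]
tend to zero in probability.

\emph{Step 2: an estimate in equilibrium.} The dynamics restricted to $B_x$ is irreducible for each number of particles. Let $\gamma_x>0$ be the smallest of the finitely many spectral gaps. This is a stationary field. By \eqref{eq:erg}, the sites with $\gamma_x<1/M$ contribute at most $C\cP(\gamma_0<1/M)$ to $\limsup|W_N|$. We may therefore fix $M\in\N$ and assume that $b_N$ vanishes at those sites.

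Consider the system in a box $\Lambda_L$ that contains all the blocks. Let $D$ be its Dirichlet form with respect to $\mu$, and $D_x$ the part coming from the bonds inside $B_x$. Let $\mu(\varphi^2)=1$ and $\bar\varphi:=\mu(\varphi\mid\mathcal F_x)$. If $\gamma_x\ge1/M$, then
\[
|\mu(u_x\varphi^2)|=\big|\mu\big(u_x(\varphi-\bar\varphi)(\varphi+\bar\varphi)\big)\big|\le2\sqrt{MD_x(\varphi)} .
\]
Since $\sum_xD_x\le|\Lambda_\ell|D$, we get for $\lambda\in\R$
\[
\lambda\sum_{x\in\Lambda_{rN}}b_N(s,x)\,\mu(u_x\varphi^2)-N^2D(\varphi)\le\lambda^2M|\Lambda_\ell||\Lambda_{rN}|N^{-2}.
\]
The Feynman--Kac inequality \cite[Appendix 1, Lemma 7.2]{KL} bounds $\log\E_\mu e^{\lambda N^dW_N}$ by the time integral of the supremum over $\varphi$ of the left-hand side. Thus
\begin{equation}\label{eq:FK}
\E_\mu\exp(\lambda N^dW_N)\le\exp(C\lambda^2N^{d-2}).
\end{equation}
The constant does not depend on $L$. By the finite-volume approximation of Appendix \ref{app:ladder}, \eqref{eq:FK} also holds for the infinite system.

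\emph{Step 3: change of the initial law.} Let $\mu'$ be $\mu$ conditioned to agree with $\zeta^N$ on $\Lambda_{RN}$. Its density with respect to $\mu$ is at most $\prod_{y\in\Lambda_{RN}}2^{\alpha_y}\le e^{C_RN^d}$. For $\delta>0$ and $\lambda>C_R/\delta$, \eqref{eq:FK} gives
\[
\P_{\mu'}(|W_N|>\delta)\le2\exp\big((C_R-\lambda\delta)N^d+C\lambda^2N^{d-2}\big)\to0 .
\]
Run the processes started from $\zeta^N$ and from $\mu'$ with the same clocks and the same initially occupied slots in $\Lambda_{RN}$. Mark the second one by a prime. A slot can differ in the two processes only if its backward path ends outside $\Lambda_{RN}$. So $\E|\theta_s(y)-\theta'_s(y)|\le S^N_s\ind_{\Lambda^c_{RN}}(y)$. Also $|u_x(\eta)-u_x(\eta')|\le C\sum_{y\in B_x}|\theta(y)-\theta'(y)|$. Therefore, for $N\ge\ell$,
\[
\E|W_N-W_N'|\le C|\Lambda_\ell|\int_0^T\big\langle\ind_{\Lambda_{(r+1)N}},S^N_s\ind_{\Lambda^c_{RN}}\big\rangle_N\dd s .
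\]
The integrand is bounded. By \eqref{eq:far}, the integral vanishes as $N\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proposition}\label{pr:fdd}
Under the hypotheses of Theorem \ref{th:clt}, the finite-dimensional distributions of $\sY^N$ converge to those of $\sY$.
\end{proposition}

\begin{proof}
Fix $t_1,\dots,t_n\le T$ and $G^1,\dots,G^n\in\Sch$. By linearity it is enough to treat $\sum_k\sY^N_{t_k}(G^k)$. Put
\[
g^N_s:=\sum_k\ind_{\{s<t_k\}}S^N_{t_k-s}G^k_N,\qquad g_s:=\sum_k\ind_{\{s<t_k\}}\cS_{t_k-s}G^k,
\]
so that $\sum_k\sZ^N_{t_k}(G^k)=I^N_T[g^N]$.

\emph{Step 1: gradients.} We claim that $\int_0^T\cD_N(g^N_s,g_s)\dd s\to0$. It suffices to consider $\int_0^t\cD_N(S^N_sG_N,\cS_sG)\dd s$. By \eqref{eq:erg}, $\cD_N(0,\cS_sG)\le C$ uniformly in $N$ and $s\le T$. On $[\delta,t]$ the integrand is therefore bounded, by \eqref{eq:spec}, and it tends to zero by \eqref{eq:semi}. The integral over $[0,\delta]$ is at most
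\[
\|G_N\|_{2,N}^2-\|S^N_\delta G_N\|_{2,N}^2+C\delta\ \to\ m\int\big(G^2-(\cS_\delta G)^2\big)+C\delta .
\]
This vanishes as $\delta\to0$, which proves the claim.

\emph{Step 2: deterministic initial data.} Start from configurations $\zeta^N$ consistent with $\bar\rho$. By \eqref{eq:qv} and Step 1,
\[
\langle I^N[g^N]\rangle_t=\int_0^t\frac1{N^d}\sum_{x,i}\omega^i_x\big(\nabla g_s(\tfrac xN)\cdot V^i_x\big)^2c^i(\theta_s,x)\dd s+o(1).
\]
The weight multiplying $c^i$ is at most $Ch^i_x(1+|x/N|)^{-d-1}$. By \eqref{eq:erg}, the sites with $x\notin\Lambda_{rN}$ or $h^i_x>M$ contribute arbitrarily little when $r$ and $M$ are large. On the other sites the weights are bounded, so Lemma \ref{le:loceq} lets us replace $c^i$ by $2\rho_s(1-\rho_s)$. Then \eqref{eq:erg} and dominated convergence in $s$ give, in probability,
\[
\langle I^N[g^N]\rangle_t\to\mathsf v(t):=2\int_0^t\!\!\int\rho_s(1-\rho_s)\,\nabla g_s\cdot a\nabla g_s\dd z\dd s .
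\]
The jumps of $I^N[g^N]$ are at most $CN^{-d/2}$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, $I^N_T[g^N]$ converges to a centered Gaussian variable with variance $\mathsf v(T)$. Since $2a=m\varSigma$, this is the variance prescribed by \eqref{eq:cov}.

\emph{Step 3: random initial data.} Let $\psi_N(\eta):=\E_\eta\exp(\mathrm iI^N_T[g^N])$. Let $\Delta_N(\eta)$ be the distance between $N^{-d}\sum_x\eta(x)\delta_{x/N}$ and $m\bar\rho(z)\dd z$ in a metric for vague convergence. Since $\eta\le\alpha$, \eqref{eq:erg} shows that $\Delta_N(\zeta^N)\to0$ implies consistency of $(\zeta^N)$.

Choose $\eps_N\to0$ with $\nu_N(\Delta_N>\eps_N)\to0$. Step 2 applies to every sequence with $\Delta_N(\zeta^N)\le\eps_N$. Hence $\psi_N\to e^{-\mathsf v(T)/2}$ uniformly on $\{\Delta_N\le\eps_N\}$, and therefore in $\nu_N$-probability. By \eqref{eq:var0} and \eqref{eq:semi}, $\sY^N_0[S^N_tG_N]-\sY^N_0(\cS_tG)\to0$ in $L^2(\nu_N)$. Conditioning on $\eta_0$ in \eqref{eq:split}, we conclude that
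\[
\E_{\nu_N}\exp\Big(\mathrm i\sum_k\sY^N_{t_k}(G^k)\Big)\to e^{-\mathsf v(T)/2}\ \E\exp\Big(\mathrm i\,\sY_0\Big(\sum_k\cS_{t_k}G^k\Big)\Big).\qedhere
\]
\end{proof}

\appendix

\section{Ladder construction and mild solution}\label{app:ladder}

We use the ladder representation of \cite[Appendix A]{FRS}; see \cite{CFRS} for unbounded occupancies. Site $x$ carries slots $(x,j)$, $1\le j\le\alpha_x$. Each pair of slots $\{(x,j),(y,k)\}$ with $x\sim y$ has an independent Poisson clock of rate $\omega_{xy}/(\alpha_x\alpha_y)$. Choose $\tilde\eta_0(x,j)\in\{0,1\}$ with $\sum_j\tilde\eta_0(x,j)=\eta_0(x)$.

From a slot $v$ at time $t$, go backwards in time, and move to the other slot of the pair whenever a clock involving the current slot rings. If this path reaches time $0$ at a slot $v'$ after finitely many moves, set $\tilde\eta_t(v):=\tilde\eta_0(v')$. Otherwise set $\tilde\eta_t(v):=0$. Each slot has finitely many clocks, and its content changes only by an exchange when one of them rings. By symmetry among the slots of a site, $\eta_t(x):=\sum_j\tilde\eta_t(x,j)$ is a Markov process with the rates \eqref{eq:L}.

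The backward path is the minimal Markov chain on the slots, and its transition function $\tilde p_t$ is symmetric. Its projection on $\Z^d$ is the walk $X$, with transition function $p_t$. Hence
\[
\E_\eta[\eta_t(x)]=\sum_{y,k}\tilde\eta_0(y,k)\sum_j\tilde p_t\big((y,k),(x,j)\big)=\sum_y\eta(y)\,p_t(y,x).
\]
Since $\alpha_yp_t(y,x)=\alpha_xp_t(x,y)$, this is \eqref{eq:dual}.

Suppose that the walk does not explode. Then a.s.\ all backward paths from rational times are finite. The path from $(v,t)$ depends only on the last ring at $v$ up to time $t$. So the paths from $(v,t)$, $t\le T$, visit finitely many slots in total. Let $\tilde\eta^L$ be the process that uses only the clocks inside $\Lambda_L$. It follows that a.s., for every $v$ and $T$, we have $\tilde\eta^L_t(v)=\tilde\eta_t(v)$ for all $t\le T$ once $L$ is large.

\begin{proof}[Proof of Lemma \ref{le:mild}]
Speed up time by $N^2$, and let $\bar{\mathcal N}^{x,i,j,k}$ be the compensated clock of the pair $\{(x,j),(x+e_i,k)\}$. Define
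\[
I^N_t[g]:=N^{-d/2}\sum_{x,i,j,k}\int_0^t\nabla_ig_s(x)\big(\tilde\eta_{s-}(x,j)-\tilde\eta_{s-}(x+e_i,k)\big)\dd\bar{\mathcal N}^{x,i,j,k}_s .
\]
The summands are orthogonal martingales without common jumps, and
\[
\sum_{j,k}\big(\tilde\eta(x,j)-\tilde\eta(x+e_i,k)\big)^2=\alpha_x\alpha_{x+e_i}\,c^i(\theta,x).
\]
So the series converges in $L^2$, uniformly in $t\le T$. Formula \eqref{eq:qv} and the bound on the jumps follow.

For the finite system in $\Lambda_L$, \eqref{eq:mild} and \eqref{eq:dynkin} are instances of Dynkin's formula. There they involve the semigroup $S^{N,L}_t$ and the resolvent $R^{N,L}$ of the walk whose jumps out of $\Lambda_L$ are suppressed, applied to $u\ind_{\Lambda_L}$. We extend functions by zero outside $\Lambda_L$, and we set gradients to zero on bonds not contained in $\Lambda_L$.

By non-explosion and symmetry, $S^{N,L}_tu\to S^N_tu$ in $\ell^1(\alpha)$ as $L\to\infty$ when $u$ is supported at one site. By contractivity the same holds for all $u\in\ell^1(\alpha)$, and then also for $w^L:=R^{N,L}u$. As $\alpha\ge1$, these convergences hold in $\ell^2(\alpha)$ and pointwise too. The energies converge as well. For the semigroup this follows from the identity in \eqref{eq:spec}, and for the resolvent from $\cE_N(w)=\langle u,w\rangle_N-\|w\|_{2,N}^2$; both identities also hold in $\Lambda_L$.

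Pointwise convergence and convergence of norms imply that the gradients converge strongly in $L^2([0,t];\ell^2(\omega))$. Together with $\tilde\eta^L\to\tilde\eta$ and dominated convergence, this shows that the stochastic integrals converge in $L^2$. The remaining terms converge by the $\ell^1(\alpha)$ convergence and $0\le\theta\le1$.
\end{proof}

\section{Proofs of auxiliary results}\label{app:aux}

\subsection{Proof of Proposition \ref{pr:ex}}

In case (i) take $\Psi(x)=\xi\cdot x$. In case (ii) take the cocycle with $\Psi(1)=\xi/(\omega^1\EE[1/\omega^1])$, whose energy is $\xi^2/\EE[1/\omega^1]$.

In case (iii) let $f$ be the lexicographically smallest site in the cluster of the origin. Then $f\in L^2(\cP)$, and $\Psi(x):=\xi\cdot(x+f_x-f)$ is a cocycle of slope $\xi$ which is constant on clusters. Its energy is at most $M\sum_i\EE[\Psi(e_i)^2]<\infty$. Suppose that the range of dependence is finite. Then a given self-avoiding path of $n$ bonds has all its conductances above $M$ with probability at most $\max_i\cP(\omega^i>M)^{cn}$, where $c>0$ does not depend on $M$. For large $M$, a union bound over paths shows that the diameter has an exponential tail.

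Now assume \eqref{eq:FRS}. Let the variables $\beta$ below be i.i.d.\ and $\N$-valued, with infinite second moment and finite moments of all lower orders. The environment $\alpha_x=\beta_x+\beta_{x+e_1}$ has finite range of dependence, and $\EE[\omega^1]\ge\EE[\beta_{e_1}^2]=\infty$.

For $d\ge2$ let $\alpha_x=\beta_{x\cdot e_d}$, which is stationary and ergodic. Since $\omega^1=\beta_0^2$ is invariant under $\tau_{e_1}$, the vector $J=(\omega^1\wedge n)e_1$ is a current. It satisfies $\|J/\omega\|_H^2\le|\EE J|$, and $|\EE J|\to\infty$ as $n\to\infty$. So $\kappa=\infty$, and \eqref{FC} fails by Lemma \ref{le:Phi}. The last coordinate of the walk is the one-dimensional walk in the environment $\beta$. It does not explode, by (ii) and Theorem \ref{th:hom}. The jump rates in the other directions depend only on this coordinate, so the walk does not explode either.\qed

\subsection{Proof of Corollary \ref{co:strong}}

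Choose $G\in C_c^\infty$ with $G\ge\ind_{[-r,r]^d}$. By symmetry and \eqref{eq:semi} with $p=1$, the upper limit in \eqref{eq:far} is at most $m\int_{|z|_\infty\ge R}\cS_tG$. This proves \eqref{eq:far}.

Let $u_N:=S^N_t(\zeta^N/\alpha)$. For fixed $R$, the functions $S^N_t(\ind_{\Lambda_{RN}}\zeta^N/\alpha)$ take values in $[0,1]$ and have bounded energy by \eqref{eq:spec}. By Lemma \ref{le:lower} they are relatively compact in $L^1_{\rm loc}$. By \eqref{eq:far} and $\alpha\ge1$, they approximate $u_N$ in $L^1_{\rm loc}$ as $N\to\infty$ and then $R\to\infty$. So $(u_N)$ is relatively compact too.

Let $u$ be a limit point and $G\in\Sch$. By \eqref{eq:weak}, \eqref{eq:semi} and consistency,
\[
m\int uG=\lim\langle u_N,G_N\rangle_N=\lim\langle\zeta^N/\alpha,S^N_tG_N\rangle_N=m\int\bar\rho\,\cS_tG=m\int\rho_tG .
\]
Hence $u=\rho_t$.\qed

\end{document}
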